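\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathrsfs,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pv}{\operatorname{pv}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\X}{\mathscr X}
\newcommand{\Y}{\mathscr Y}
\newcommand{\Res}{\mathscr R}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}

\begin{document}

\title{Finite-time collapse of vortex sheets to a point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a solution of the unforced two-dimensional incompressible Euler equations whose vorticity is carried by eight disjoint analytic arcs that shrink to a single point in finite time. The kinetic energy is finite and constant before the collapse, and all of it concentrates into a Dirac mass at the collapse time. Afterwards the fluid is at rest. Reversing time gives classical vortex sheets that emerge from a motionless fluid.

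The solution is discretely self-similar and has zero total circulation. We also show that arcs with nonzero total circulation cannot collapse, and that no collapse of arcs is exactly self-similar.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

It has been known since Gr\"obli's thesis \cite{Gro} that three point vortices can spiral into one another and collide in finite time. Point vortices have infinite energy, so one would like to know whether a genuine solution of the two-dimensional Euler equations can collapse in this way. Chen, Walsh, and Wheeler \cite{CWW} single this out as a basic question of vortex dynamics. Their own imploding solutions solve a free boundary problem, in which the vortex cores consist of a second, compressible phase. These cores lose area, and their pressure diverges and does work on the surrounding liquid.

Neither effect is available to a single incompressible fluid filling the plane. Bounded vorticity gives global solutions \cite{Yud}, and conservation of area prevents a patch or a closed vortex sheet from shrinking to a point. Finite energy prevents vorticity of one sign from concentrating, a fact that underlies Delort's theorem \cite{Del}. This leaves \emph{open} vortex sheets of both signs as the natural candidates.

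The rigorously known singularities of vortex sheets are of other kinds. Analytic sheets can develop curvature singularities \cite{Moo,DR,CO}, and logarithmic spirals, which have infinite energy, can blow up \cite{JS}. The work closest to ours is that of O'Neil \cite{ON}, who computed self-similar collapsing configurations numerically; they contain point vortices as well as sheets. Rigorous constructions near point vortices have produced rigidly moving closed sheets \cite{CQZ}.

A related question, going back to DiPerna and Majda \cite{DM}, is how kinetic energy can concentrate when the vorticity is a measure. Luo and Yang \cite{LY} recently found energy concentration on a circle for a collapsing cavity in three dimensions. For Lipschitz velocities, Chae and Wolf \cite{CW} exclude discretely self-similar blowup at the energy-conserving scale in $\R^3$. Among very rough solutions there is great flexibility: Scheffer \cite{Sche} constructed a flow that starts from rest, and convex integration now gives nonunique solutions with integrable or measure vorticity \cite{BCK,DW}; see also \cite{Li}. Those constructions do not produce classical sheets.

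In this paper we show that finitely many analytic vortex sheets can collapse to a point and carry all the energy of the fluid with them.

\subsection{Governing equations}

We consider weak solutions of
\begin{equation}\label{euler}
\partial_t u+\nabla\cdot(u\otimes u)+\nabla p=0,\qquad \nabla\cdot u=0
\end{equation}
in $\R^2\cong\C$, the first equation being tested against compactly supported divergence-free fields. Let
\[
d\sigma(s):=\tfrac2\pi\sqrt{1-s^2}\,ds,\qquad s\in[-1,1].
\]

\begin{definition}
A \emph{system of analytic vortex sheets} on a time interval $I$ consists of constants $\gamma_1,\dots,\gamma_M\in\R\setminus\{0\}$ and real-analytic maps $x_j\colon[-1,1]\times I\to\C$. At each time the $x_j(\cdot,t)$ are embeddings with disjoint images, and they satisfy the Birkhoff--Rott equation
\begin{equation}\label{BR}
i\partial_t\bar x_j(s,t)=V_j(s,t):=\sum_{k}\gamma_k\,\pv\!\int\frac{d\sigma(s')}{x_j(s,t)-x_k(s',t)}.
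\end{equation}
\end{definition}

The vorticity is $\omega=2\pi\sum_j\gamma_j(x_j)_\#\sigma$. Off the union $\Sigma(t)$ of the arcs, the velocity is
\[
u_1-iu_2=F(x,t):=-i\sum_j\gamma_j\int\frac{d\sigma(s)}{x-x_j(s,t)}.
\]
The strength of each sheet vanishes at its endpoints. As we recall in Lemma~\ref{velocity}, $u(\cdot,t)$ is then bounded, $u$ solves \eqref{euler}, and
\[
\mathcal H:=-\sum_{j,k}\gamma_j\gamma_k\iint\log|x_j(s,t)-x_k(s',t)|\,d\sigma(s)\,d\sigma(s')
\]
is conserved.

\subsection{Statement of results}

\begin{theorem}[Collapse]\label{main}
For every $\kappa>0$ there is a system of eight analytic vortex sheets on $(-\infty,\kappa)$, with $\sum_j\gamma_j=0$, of the form
\begin{equation}\label{dss}
x_j(s,t)=\sqrt{1-t/\kappa}\;e^{i\Omega T}X_j(s,T),\qquad T=-\log(1-t/\kappa).
\end{equation}
Here $\Omega\in\R$, and the $X_j$ are periodic in $T$ with a common period. In particular, the support of the vorticity shrinks to the origin as $t\nearrow\kappa$. The diameters of the arcs can be made arbitrarily small compared with the distances between them, uniformly in time.
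\end{theorem}

\begin{corollary}[Concentration of energy]\label{cor}
Let $u$ be the velocity of this system, extended by zero for $t\ge\kappa$.
\begin{enumerate}[label=\rm(\alph*)]
\item $u$ is a weak solution of \eqref{euler} on $\R^2\times\R$. It belongs to $C(\R;L^q)$ for $1\le q<2$, and $\nabla u(t)$ is a measure whose total variation is bounded uniformly in $t$.
\item The kinetic energy equals a constant $E\in(0,\infty)$ for $t<\kappa$, and $\frac12|u(t)|^2\rightharpoonup E\delta_0$ as $t\nearrow\kappa$.
\item The weak solution $-u(x,\kappa-t)$ vanishes for $t\le0$ and is a system of eight analytic vortex sheets for $t>0$.
\end{enumerate}
\end{corollary}

To our knowledge, this is the first rigorous example of classical vortex sheets that collapse to a point, or that concentrate their energy at a point, in an unforced incompressible fluid. We make no claim of stability, and the solution in (c) of course violates the energy inequality at $t=0$.

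The collapse has the square-root rate of Gr\"obli's. However, the total circulation vanishes, and the profiles are periodic instead of stationary. Both differences are unavoidable.

\begin{theorem}[Rigidity]\label{rigid}
Consider any system of analytic vortex sheets, and put $\Gamma=\sum_j\gamma_j$.
\begin{enumerate}[label=\rm(\alph*)]
\item If $\Sigma(t)$ lies in a disk of radius $R$, then $\Gamma^2\log(1/R)\le\mathcal H$. Collapse to a point therefore requires $\Gamma=0$.
\item The sheets obey the monotonicity formula
\begin{equation}\label{mono}
\frac{d}{dt}\sum_j\gamma_j\int\arg\partial_sx_j\,d\sigma=\frac1{2\pi}\int_{\C\setminus\Sigma(t)}|\partial_xF|^2>0 .
\end{equation}
Hence, if $\Gamma=0$, the system cannot have the self-similar form $x_j=x_0(t)+L(t)X_j(s)$.
\end{enumerate}
\end{theorem}

Self-similarly collapsing point vortices satisfy $\sum_{j\ne k}\gamma_j\gamma_k=0$, so they have $\Gamma^2=\sum_j\gamma_j^2>0$. By (a), none of these configurations can be desingularized into collapsing arcs. Theorem~\ref{main} rests on a different mechanism.

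\subsection{Plan of the article}

A short arc spins rapidly about its center, and its length is an adiabatic invariant. If the arcs are to shrink along with the distances between them, the fast spins must draw energy from the slow orbital motion. We arrange this through a resonance, in the spirit of Poincar\'e's continuation of periodic orbits.

Section~\ref{prelim} sets up similarity variables and function spaces. In Section~\ref{spin} we construct a nondegenerate periodic motion of six arcs near a rotating point vortex equilibrium. Each arc spins $N\gg1$ times relative to the equilibrium during one revolution, and the time-averaged vorticity has a nonzero multipole moment of order $2N$.

In Section~\ref{collapse} we add two weak, distant arcs that cancel the angular impulse. The averaged field of the inner arcs pushes them radially, and the conservation laws force the inner arcs to follow. This drift is much smaller than the error in any low-order expansion. We detect it by freeing a parameter, which turns it into a Taylor coefficient of an analytic function. Theorem~\ref{rigid} is proved in Appendix~\ref{app}.

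\section{Preliminaries}\label{prelim}

\subsection{Notation}

For $f$ periodic in time, $\av f$ denotes the time average of $\int f\,d\sigma$. We write $U_n$ for the Chebyshev polynomials of the second kind, which are orthonormal for $\sigma$. Thus $U_0=1$, $U_1=2s$, and $\int s^2\,d\sigma=1/4$. The divided difference of $a$ is $\Delta a(s,s'):=(a(s)-a(s'))/(s-s')$. Dots denote variations. Banach spaces are real unless we complexify them, and ``analytic'' means real-analytic.

\subsection{The velocity field}

Symmetrizing in $(j,s)$ and $(k,s')$ shows that any $C^1$ family of disjoint analytic arcs, whether or not it solves \eqref{BR}, satisfies
\begin{equation}\label{symm}
\sum_j\gamma_j\int x_jV_j\,d\sigma=\frac12\Big(\sum_j\gamma_j\Big)^2,\qquad
\sum_j\gamma_j\Re\int V_j\,\partial_tx_j\,d\sigma=-\frac12\frac{d\mathcal H}{dt}.
\end{equation}
For the second identity, write the diagonal terms of $\mathcal H$ as $\log|s-s'|+\log|\Delta x_j|$ before differentiating. The next lemma is standard; compare \cite{Scho,LNS}.

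\begin{lemma}[Velocity]\label{velocity}
For a system of analytic vortex sheets, the following hold locally uniformly in time.
\begin{enumerate}[label=\rm(\alph*)]
\item $F$ is bounded, and near the arcs $|\partial_xF|\le Cd^{-1/2}$, where $d$ is the distance to the nearest endpoint. The limits of $F$ from the left and right of the $j$-th arc are
\[
F_\pm=\partial_t\bar x_j\pm D_j,\qquad\text{where}\quad D_j\,\partial_sx_j\,ds=-\pi\gamma_j\,d\sigma .
\]
\item $u$ is a weak solution of \eqref{euler}, and $\mathcal H$ is constant. If $\sum_j\gamma_j=0$, then $\frac12\|u\|_{L^2}^2=\pi\mathcal H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $x_j$ extends conformally to a neighborhood of $[-1,1]$. There,
\[
\int\frac{d\sigma(s')}{x_j(w)-x_j(s')}=\frac{2(w-\sqrt{w^2-1})}{\partial_sx_j(w)}+\text{a holomorphic function of }w .
\]
Together with the Plemelj formula, this gives (a).

Let $\varphi$ be a test function and $\mathbf K$ the Biot--Savart kernel. Symmetrizing \eqref{BR} gives
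\[
\frac d{dt}\int\varphi\,d\omega=\frac12\iint\mathbf K(x-y)\cdot(\nabla\varphi(x)-\nabla\varphi(y))\,d\omega(x)\,d\omega(y).
\]
For smooth vorticity the right side equals $-\int u\otimes u:\nabla\nabla^\perp\varphi$. This identity passes to our $\omega$ by mollification, because $u$ is bounded, $\omega$ has no atoms, and the integrand is bounded and continuous off the diagonal. Since $\int\varphi\,d\omega=-\int u\cdot\nabla^\perp\varphi$, we obtain \eqref{euler}. Conservation of $\mathcal H$ follows from \eqref{symm}, as $V_j\partial_tx_j=i|\partial_tx_j|^2$. The last claim is Green's identity.
\end{proof}

\subsection{Similarity variables}

Fix once and for all
\[
\nu:=(\sqrt2-1)/2 .
\]
We use centrally symmetric systems of $2m$ arcs $\pm Lz_j(s,\tau)$, $j=1,\dots,m$, in which both members of the $j$-th pair have strength $\gamma_j$. Here
\begin{equation}\label{Ldef}
L=e^{i\bar b\tau/\nu},\qquad dt=\nu^{-1}|L|^2\,d\tau,\qquad b\in\C .
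\end{equation}
Equation \eqref{BR} becomes
\begin{equation}\label{profile}
\Res_j(z,b,\gamma):=(i\nu\partial_\tau+b)\bar z_j-\gamma_j\B[z_j]-\E_j(z_j)=0,
\end{equation}
where
\begin{gather*}
\B[a](s):=\pv\!\int\frac{d\sigma(s')}{a(s)-a(s')},\qquad \E_j(w):=\sum_k\gamma_k\int K_{jk}(w,z_k(s'))\,d\sigma(s'),\\
K_{jj}(w,w'):=\frac1{w+w'},\qquad K_{jk}(w,w'):=\frac1{w-w'}+\frac1{w+w'}\quad(j\ne k).
\end{gather*}
If $\Im b<0$, set $\kappa=1/(2|\Im b|)$. Then $|L|^2=1-t/\kappa$ and $T=\tau/(\nu\kappa)$, so a periodic solution of \eqref{profile} has the form \eqref{dss}. The substitution $z(s,\tau)\mapsto\bar z(s,-\tau)$ replaces $b$ by $\bar b$, and $\kappa$ can be changed by rescaling. Our task is therefore to find a periodic solution of \eqref{profile} with $\Im b\ne0$.

\begin{lemma}[Balance laws]\label{balance}
Let $z$ be any periodic family of disjoint analytic arcs, and put $J:=\sum_j\gamma_j\av{|z_j|^2}$. Then
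\begin{align*}
\sum_j\gamma_j\Re\av{iz_j\Res_j}&=-J\Im b,\\
\sum_j\gamma_j\Re\av{(\nu\partial_\tau z_j+z_j\Im b)\Res_j}&=\Big(J\Re b-\big(\textstyle\sum_j\gamma_j\big)^2\Big)\Im b .
\end{align*}
\end{lemma}

\begin{proof}
By periodicity, $\sum_j\gamma_j\av{\bar z_j\partial_\tau z_j}=iS$ with $S$ real. Applying \eqref{symm} to the $2m$ arcs gives
\[
\sum_j\gamma_j\av{z_j\Res_j}=\nu S+bJ-\Big(\sum_j\gamma_j\Big)^2,\qquad \sum_j\gamma_j\Re\av{\Res_j\partial_\tau z_j}=-S\Im b .
\]
Both identities follow.
\end{proof}

\subsection{The Birkhoff--Rott operator on an arc}

For $W\ge1$, let $\Y_W$ and $\X_W$ be the spaces of series $f=\sum_{n\ge0,\,k\in\Z}f_{nk}U_n(s)e^{ik\theta}$ with finite norms
\[
\|f\|_{\Y_W}:=\sum|f_{nk}|2^nW^{|k|},\qquad\|f\|_{\X_W}:=\sum(1+n+|k|)|f_{nk}|2^nW^{|k|}.
\]
The time variable will be called $\theta$ or $\tau$ according to the context. For $W>1$ these functions are jointly analytic. Since $U_mU_n=\sum_{j=0}^{\min(m,n)}U_{m+n-2j}$, the space $\Y_W$ is a Banach algebra, up to a constant independent of $W$. So is its analogue for functions of $(s,s',\theta)$.

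\begin{lemma}[Self-induction]\label{self}
The map $\B\colon\X_W\to\Y_W$ is analytic on the open set where $\Delta a$ is invertible in this algebra. It is bounded on a ball about $a=s$, with radius and bound independent of $W$. Moreover,
\[
\B[s]=2s,\qquad D\B[s]U_n=-2nU_n,\qquad \int\B[a]\,d\sigma=0,\qquad\int a\B[a]\,d\sigma=\tfrac12,
\]
and $\B[Z+ea]=e^{-1}\B[a]$ when $Z$ and $e\neq0$ do not depend on $s$.
\end{lemma}

\begin{proof}
With $U_{-1}=0$, we have the classical identities
\[
\Delta U_n=2\sum_{j=0}^{n-1}U_j(s)U_{n-1-j}(s'),\qquad \pv\!\int\frac{U_n(s')}{s-s'}\,d\sigma(s')=U_{n+1}(s)-U_{n-1}(s).
\]
The first shows that $\Delta$ maps $\X_W$ boundedly into the algebra of functions of $(s,s',\theta)$. The second shows that $\mathcal Cf:=\pv\int f(s,s')(s-s')^{-1}d\sigma(s')$ maps that algebra boundedly into $\Y_W$. As $\B[a]=\mathcal C(1/\Delta a)$, the analyticity and the bounds follow. Using $U_jU_{n-j}-U_{j-1}U_{n-1-j}=U_n$, we find $D\B[s]U_n=-\mathcal C\Delta U_n=-2nU_n$. The two integrals follow by symmetrization, and the rest is immediate.
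\end{proof}

The terms $\E_j(z_j)$ are likewise analytic wherever their denominators are invertible.

An isolated straight arc rotates rigidly. In its own frame it is the zero $a=s$ of the map $a\mapsto i\partial_\theta\bar a+\beta(\bar a-\frac12\B[a])$, where $\beta\ne0$ is the angular velocity. By Lemma~\ref{self}, the linearization $\mathscr D_\beta$ acts on $\dot a=(\varrho(\theta)+i\psi(\theta))U_n$ by
\begin{equation}\label{Dbeta}
\mathscr D_\beta\dot a=\big[(n+1)\beta\varrho+\partial_\theta\psi+i\big(\partial_\theta\varrho+(n-1)\beta\psi\big)\big]U_n .
\end{equation}
At a real frequency $k$, this is a $2\times2$ system with determinant $(n^2-1)\beta^2+k^2$. Hence, locally uniformly in $\beta\ne0$,
\begin{equation}\label{elliptic}
\text{the inverse matrix is $O\big((n+|k|)^{-1}\big)$ if $n\ge2$, or if $n=1$ and $|k|\ge\tfrac12$.}
\end{equation}
This reflects the Kelvin--Helmholtz instability of the rotating segment, studied in \cite{PLS}. It makes the time-periodic problem elliptic, as in \cite{DR,Wu}, so that no small divisors occur.

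\section{A periodic motion of six spinning arcs}\label{spin}

In this section $m=3$, $b=0$, and
\[
\gamma=\gamma^*:=(1+\eta^2,\,-1,\,-\eta^2).
\]
Given an integer $N$, we write $\X$ and $\Y$ for the spaces of $2\pi$-periodic functions of $\tau$ with weight $W=2^{1/N}$.

\begin{theorem}[Spinning arcs]\label{core}
There is $\eta>0$ such that, for all large $N$, the equation $\Res(z,0,\gamma^*)=0$ has a solution $z^*\in\X^3$. The six arcs are embedded, have diameter $O(N^{-1/2})$, and stay at distances bounded below independently of $N$. Moreover:
\begin{enumerate}[label=\rm(\alph*)]
\item $J^*:=\sum_j\gamma_j^*\av{|z_j^*|^2}<0$.
\item The moments $Q_n(\tau):=\sum_j\gamma_j^*\int(z_j^*)^n\,d\sigma$ satisfy
\[
\av{Q_2}=0,\qquad \hat Q:=\av{e^{2i(N-1)\tau}Q_2}\ne0,\qquad\av{Q_{2N}}\ne0 .
\]
\item $\mathscr L:=D_z\Res(z^*,0,\gamma^*)\colon\X^3\to\Y^3$ is Fredholm of index $0$, and $\dim\ker\mathscr L\le2$.
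\end{enumerate}
\end{theorem}

\subsection{A point vortex configuration}

Point vortices at $\pm e^{i\tau}Z_j(\tau)$ move according to
\[
i\partial_\tau\bar Z=G^0(Z),\qquad G_j^0(Z):=\nu^{-1}\sum_k\gamma_kK_{jk}(Z_j,Z_k)-\bar Z_j .
\]
We start from a rotating rhombus, a classical equilibrium (see \cite{HRS}), and place a weak pair at stagnation points outside it. Let $r_0:=3+2\sqrt2$.

\begin{lemma}[Equilibrium]\label{pvlemma}
For $0\le\eta\ll1$, the map $G^0$ has a zero $Z^\eta\in\R_+\times i\R_+\times\R_+$ that depends continuously on $\eta$ and has the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item $1=|Z_1^0|<\sqrt{r_0}=|Z_2^0|<|Z_3^0|$.
\item $DG^0(Z^\eta)$ is an automorphism of $\R\times i\R\times\R$. Write the linearized motion as $\partial_\tau\dot Z=A\dot Z$ on $\R^6$. Then $\ker A$ is spanned by $iZ^\eta$, and $A$ has no eigenvalue in $i\R\setminus\{0\}$.
\item For $\eta>0$ and $k=2,3$, the number
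\[
\mathsf c_k:=\partial_1\partial_2^2K_{1k}(Z_1^\eta,Z_k^\eta)=\partial_1\partial_2^2K_{k1}(Z_k^\eta,Z_1^\eta)=-6\big[(Z_1^\eta-Z_k^\eta)^{-4}+(Z_1^\eta+Z_k^\eta)^{-4}\big]
\]
is real and nonzero.
\end{enumerate}
\end{lemma}

\begin{proof}
In terms of $w_j=Z_j^2$, the equations read
\begin{equation}\label{pv}
\nu|w_j|=\frac{\gamma_j}2+\sum_{k\ne j}\frac{2\gamma_kw_j}{w_j-w_k}.
\end{equation}
At $\eta=0$ they are solved by $w=(1,-r_0,v_0)$, where $v_0>1$ is determined by
\[
(v_0-1)(v_0+r_0)=2(1+r_0)/\nu=32+24\sqrt2 .
\]
Since $(r_0-1)\cdot2r_0=28+20\sqrt2$ is smaller, $v_0>r_0$. This gives (a).

With $\dot Z_j=Z_j(\varrho_j+i\psi_j)$, the linearized motion about a zero is
\[
\nu\partial_\tau\varrho=-P\psi,\qquad\nu\partial_\tau\psi=-(2\nu+P)\varrho,\qquad (P\psi)_j:=\frac4{|w_j|}\sum_{k\ne j}\frac{\gamma_kw_jw_k}{(w_j-w_k)^2}(\psi_j-\psi_k).
\]
At $\eta=0$ the matrix $P$ is block triangular. Using $(1+r_0)^2=8r_0$, its eigenvalues are
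\[
0,\qquad\frac12\Big(1-\frac1{r_0}\Big)>0,\qquad\frac4{(v_0-1)^2}+\frac{4r_0}{(v_0+r_0)^2}>0 .
\]
Thus $2\nu+P$ is invertible, and the implicit function theorem applied to \eqref{pv} gives $Z^\eta$. For small $\eta$, zero remains a simple eigenvalue of $P$, with eigenvector $(1,1,1)$, and the other two eigenvalues stay near the positive axis. The eigenvalues $\lambda$ of $A$ satisfy $\nu^2\lambda^2=p(p+2\nu)$ for an eigenvalue $p$ of $P$. This proves (b).

Clearly $\mathsf c_3<0$. Put $r=-w_2/w_1$ and $v=w_3/w_1$. Then
\[
\mathsf c_2=-12w_1^{-2}(1-6r+r^2)(1+r)^{-4},
\]
and the only root of this expression near $r_0$ is $r_0$ itself. Eliminating $\nu w_1$ from the first two equations of \eqref{pv} gives
\[
\frac{\gamma_2}{2r}+\frac{2\gamma_1}{1+r}+\frac{2\gamma_3}{r+v}=\frac{\gamma_1}2+\frac{2\gamma_2}{1+r}+\frac{2\gamma_3}{1-v}.
\]
If $r=r_0$, this reduces to
\[
\eta^2\Big(\frac2{1+r_0}-\frac12-\frac2{r_0+v}-\frac2{v-1}\Big)=0 .
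\]
The bracket is negative because $r_0>3$. Hence $r\ne r_0$ when $\eta>0$.
\end{proof}

\subsection{Existence}

Let $\varsigma:=(1,-1,-1)$ be the signs of the circulations. Put $\chi_1=1$, and choose $\chi_2,\chi_3\in\{1,i\}$ so that $\chi_k^2\mathsf c_k>0$. Set
\[
h=\ell^2=\frac1N,\quad\theta=N\tau,\quad\beta_j:=\varsigma_j+\ell^2,\quad\ell_j:=\ell\sqrt{\frac{2\gamma_j}{\nu\beta_j}},\quad e_j:=\chi_je^{i\varsigma_j\theta}.
\]
We make the ansatz
\[
z_j=e^{i\tau}\hat z_j,\qquad\hat z_j=Z_j(\theta)+\ell_je_j(\theta)a_j(s,\theta),\qquad\int a_j\,d\sigma=0 .
\]
Splitting \eqref{profile} into its $\sigma$-mean and the remainder gives
\begin{subequations}\label{CS}
\begin{align}
i\partial_\theta\bar Z_j-hG_j&=0,& G_j&:=\nu^{-1}\!\int\E_j(\hat z_j)\,d\sigma-\bar Z_j,\label{C}\\
i\partial_\theta\bar a_j+\beta_j\big(\bar a_j-\tfrac12\B[a_j]\big)-he_j^2H_j&=0,& H_j&:=\frac{\E_j(\hat z_j)-\int\E_j(\hat z_j)\,d\sigma}{\nu\ell_je_j},\label{S}
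\end{align}
\end{subequations}
where $\E_j$ is now formed from $\hat z$. Expanding the kernels shows that $G_j$ and $H_j$ are analytic functions of $Z$, $a$, and the products $\ell_ke_k$, regarded as elements of $\Y_W$ near $Z^\eta$, $s$, and $0$. The bounds are independent of $W$ and $\eta$. Since the $a_k$ have mean zero, $G-G^0(Z)$ vanishes to second order in the $\ell_ke_k$.

It will be important to solve \eqref{CS} on a very wide complex strip in $\theta$.

\begin{lemma}[Existence]\label{exist}
There are $\eta_0,C>0$ such that, for $0<\eta\le\eta_0$ and $\ell\le\eta_0$, the system \eqref{CS} has a solution, $2\pi$-periodic in $\theta$, satisfying
\begin{equation}\label{strip}
\|Z-Z^\eta\|_{\X_W}+\|a-s\|_{\X_W}\le ChW^2,\qquad\|Z-\av Z\|_{\X_W}\le Ch^2W^2
\end{equation}
for every $W\in[1,\eta_0/\ell]$. The numbers $\av{Z_3}$ and $\av{sa_j}$ are real.
\end{lemma}

\begin{proof}
Let $\epsilon:=(1,-1,1)$ and $\epsilon_j':=\epsilon_j\chi_j^2$. The substitution $\hat z_j(s,\theta)\mapsto\epsilon_j\overline{\hat z_j(\epsilon_j's,-\theta)}$ is a symmetry of the equations. We work with its fixed points, which satisfy
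\[
Z_j(-\theta)=\epsilon_j\overline{Z_j(\theta)},\qquad a_j(s,-\theta)=\epsilon_j'\overline{a_j(\epsilon_j's,\theta)} .
\]
The left sides of \eqref{CS} then obey the same relations. In this class, $\av Z\in\R\times i\R\times\R$ and $\av{sa_j}\in\R$.

Replace \eqref{C} by the equivalent equation $i\partial_\theta\bar Z-\av G-h(G-\av G)=0$. The system then takes the form
\[
\big(i\partial_\theta\bar{\dot Z}-DG^0(Z^\eta)\av{\dot Z},\ \mathscr D_{\beta_j}\dot a_j\big)=\mathcal N(\dot Z,\dot a),\qquad(\dot Z,\dot a)=(Z-Z^\eta,a-s).
\]
The linear operator on the left is invertible in the symmetric class, uniformly in $W$ and $\eta$. This follows from Lemma~\ref{pvlemma}(b) and \eqref{elliptic}, except on the mode $(n,k)=(1,0)$ of $\dot a_j$. That mode is real, and the operator multiplies it by $2\beta_j$.

We have $\|\ell_ke_k\|_{\Y_W}\le C\ell W$ and $\|he_j^2\|_{\Y_W}=hW^2$. Therefore $\|\mathcal N(0)\|\le ChW^2$, and $\mathcal N$ has Lipschitz constant at most $C(hW^2+R)$ on a small ball of radius $R$. Picard iteration, which does not depend on $W$, gives a solution satisfying the first bound in \eqref{strip}. Then $\|G\|_{\Y_W}\le ChW^2$, and \eqref{C} gives the second bound.
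\end{proof}

Let $z^*$ be the corresponding solution of \eqref{profile}. Taking $W=2$ in \eqref{strip} shows that $z^*\in\X^3$ and gives the geometric assertions of Theorem~\ref{core}.

\subsection{Multipole moments}

\begin{proof}[Proof of Theorem~\ref{core}(a),(b)]
Part (a) holds because $J^*=1-r_0+O(\eta^2+h)$.

The moment $Q_2$ is $e^{2i\tau}$ times a function of $N\tau$, so $\av{Q_2}=0$ for $N\ge3$. By \eqref{strip} with $W=1$,
\[
\hat Q=\sum_j\gamma_j\av{e^{2i\theta}(Z_j^2+\ell_j^2e_j^2a_j^2)}=-\frac h{2\nu}\big(\chi_2^2+\eta^4\chi_3^2\big)+O(h^2),
\]
which is nonzero for small $h$.

It remains to treat
\[
\av{Q_{2N}}=\sum_j\gamma_j\av{e^{2i\theta}\hat z_j^{2N}} .
\]
Put $Z_*:=\av{Z_3}$ and $k_*:=\sqrt{2/\nu}/Z_*$. In the term $j=3$, shift the contour to $\theta=\vartheta-i\log W$, where $\vartheta$ is real and $W=\eta/\ell\ge1$. On this line,
\[
\ell_3e_3=h\sqrt{\frac2{\nu(1-h)}}\,\chi_3e^{-i\vartheta},
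\]
while \eqref{strip} gives $a_3=s+O(\eta^2)$ and $Z_3=Z_*+O(h\eta^2)$. As $h\le\eta^2$, we obtain
\[
\hat z_3=Z_*\Big(1+h\big(k_*\chi_3se^{-i\vartheta}+O(\eta^2)\big)\Big),\qquad
\hat z_3^{2N}=Z_*^{2N}\Big(\exp(2k_*\chi_3se^{-i\vartheta})+O(\eta^2)\Big),
\]
with constants independent of $\eta$ and $N$. Consequently
\[
\av{e^{2i\theta}\hat z_3^{2N}}=W^2Z_*^{2N}\big(\tfrac12k_*^2\chi_3^2+O(\eta^2)\big).
\]
Now fix $\eta$ so small that the last factor is bounded away from zero. By Lemma~\ref{pvlemma}(a), we may also assume that $|\hat z_1|,|\hat z_2|\le Z_*-c$ for real $\theta$ and large $N$, where $c>0$ is fixed. The terms $j=1,2$ are then exponentially smaller than the term $j=3$ as $N\to\infty$. Hence $\av{Q_{2N}}\ne0$.
\end{proof}

\subsection{Linear analysis}

From now on $\eta$ is fixed, and constants may depend on it. The perturbations in Theorem~\ref{core}(c) are $2\pi$-periodic in $\tau$, so their period is $N$ times that of the coefficients of \eqref{CS}.

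\begin{proof}[Proof of Theorem~\ref{core}(c)]
\emph{Step 1: Bloch decomposition.} The passage from $z$ to $(Z,a)$ is a linear isomorphism, so we may study the linearization of \eqref{CS}. It has the form $\mathscr L_0+\mathscr P$, where
\[
\mathscr L_0(\dot Z,\dot a)=(i\partial_\theta\bar{\dot Z},\mathscr D_{\beta_j}\dot a_j).
\]
The operator $\mathscr P$ acts at each time separately, is $2\pi$-periodic in $\theta$, and has norm $O(h)$ from $\X_2$ to $\Y_2$ by \eqref{strip}.

Separate real and imaginary parts and complexify. The space then splits into $N$ classes of functions $e^{\mu\tau}f(s,\theta)$, with $f\in\X_2$ and
\[
\mu\in i\Z,\qquad -N/2<\Im\mu\le N/2 .
\]
On such a class, the operator is $\mathscr L_0(\mu)+\mathscr P$, where $\mathscr L_0(\mu)$ is obtained by replacing $\partial_\theta$ with $\partial_\theta+h\mu$.

Let $\Pi$ be the projection onto the modes $(\dot Z,\dot\alpha s)$, with $\dot Z,\dot\alpha\in\C^3\cong\R^6$ constant. It commutes with $\mathscr L_0(\mu)$. Since $|h\mu|\le\frac12$, \eqref{elliptic} shows that $\mathscr L_0(\mu)$ is uniformly invertible on the complementary modes. Each class is therefore Fredholm of index $0$, and its kernel is isomorphic to that of the $12\times12$ Schur complement
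\[
\mathsf M(\mu)=\Pi(\mathscr L_0(\mu)+\mathscr P)\Pi-\Pi\mathscr P\big[(1-\Pi)(\mathscr L_0(\mu)+\mathscr P)(1-\Pi)\big]^{-1}(1-\Pi)\mathscr P\Pi .
\]
As $\mathscr P$ is $O(h)$ and independent of $\mu$, the resolvent identity gives
\begin{equation}\label{schur}
\mathsf M(\mu)=\mathsf M(0)+h\mu\,\mathsf I+O(h^3|\mu|),
\end{equation}
where $\mathsf I$ is the complexification of $(\dot Z,\dot\alpha)\mapsto(i\bar{\dot Z},i\bar{\dot\alpha})$.

\emph{Step 2: the matrix $\mathsf M(0)$.} This is the Jacobian of the Lyapunov--Schmidt reduction of \eqref{CS} in the space of $2\pi$-periodic functions of $\theta$, with no symmetry imposed. To compute the reduction, temporarily regard $h$ and $\ell$ as independent parameters.

For constants $(\mathsf Z,\alpha)$ near $(Z^\eta,(1,1,1))$, the complementary equations have a unique solution $(Z,a)=(\mathsf Z,\alpha s)+O(h)$ with $\Pi(Z,a)=(\mathsf Z,\alpha s)$. It is analytic in $(\mathsf Z,\alpha,h,\ell)$, so the error bounds below also hold for derivatives in $(\mathsf Z,\alpha)$. The projection of \eqref{C} is
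\begin{equation}\label{redC}
-hG^0(\mathsf Z)+O(h^2+h\ell^2).
\end{equation}

Write the projection of the left side of \eqref{S} as $\mathscr S_js$. At $h=0$ we have $\mathscr S_j=\beta_j(\bar\alpha_j-1/\alpha_j)$. The derivative of $\B$ at $\alpha_js$ is diagonal in the modes $(n,k)$. Hence the term of first order in $h$ is the projection of $-e_j^2H_j$, evaluated at $(\mathsf Z,\alpha s)$. By Taylor expansion, $e_j^2H_j$ is there a sum of multiples of
\[
\ell_j^{p-1}\ell_k^q\,e_j^{p+1}e_k^q,\qquad p\ge1,\quad q\text{ even}.
\]
Such a term has nonzero time average only if $\varsigma_k=-\varsigma_j$ and $q=p+1$. The lowest one has $p=1$ and $q=2$. It contributes $\ell^2\mathsf C_{jk}\alpha_j\alpha_k^2s+O(\ell^4)$, where
\[
\mathsf C_{jk}:=\frac{\gamma_k|\gamma_k|}{4\nu^2}\chi_j^2\chi_k^2\,\partial_1\partial_2^2K_{jk}(\mathsf Z_j,\mathsf Z_k)\quad\text{if }\varsigma_k=-\varsigma_j,\qquad\mathsf C_{jk}:=0\quad\text{otherwise}.
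\]

The terms of higher order in $h$ need not be computed. At $\ell=0$, the function $Z$ is constant, the equations \eqref{S} decouple, and $H_j$ is a constant multiple of $a_j$. The substitution $a_j(\theta)\mapsto e^{i\psi}a_j(\theta+\varsigma_j\psi)$ then multiplies $\alpha_j$ by $e^{i\psi}$ and $\mathscr S_j$ by $e^{-i\psi}$. So at $\ell=0$ the product $\alpha_j\mathscr S_j$ does not depend on the arguments of the $\alpha_k$. Altogether,
\begin{equation}\label{redS}
\alpha_j\mathscr S_j=\beta_j(|\alpha_j|^2-1)-h\ell^2\sum_k\mathsf C_{jk}\alpha_j^2\alpha_k^2+h^2\mathcal N_j(\mathsf Z,|\alpha_j|,h)+O(h\ell^3+h^2\ell)
\end{equation}
for some analytic $\mathcal N_j$.

\emph{Step 3: the kernel.} Return to $h=\ell^2$. At our solution, $\mathscr S_j=0$, $\mathsf Z=Z^\eta+O(h)$, and $\alpha_j=1+O(h)$ is real. Write $\dot\alpha=\varrho+i\psi$, and evaluate $\mathsf C_{jk}$ at $Z^\eta$, where it is real. By \eqref{schur}--\eqref{redS}, every element of $\ker\mathsf M(\mu)$ satisfies
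\begin{subequations}
\begin{align}
(\mu-A)\dot Z&=O(h)\,|(\dot Z,\varrho,\psi)|,\label{k1}\\
h\mu\psi_j+2\beta_j\varrho_j&=O(h^2)\,|(\dot Z,\varrho,\psi)|,\label{k2}\\
h\mu\varrho_j-2h^2\sum_k\mathsf C_{jk}(\psi_j+\psi_k)&=O(h^2)\big(|\dot Z|+|\varrho|+(\ell+h|\mu|)|\psi|\big).\label{k3}
\end{align}
\end{subequations}
Define $(\Lambda\psi)_j:=-4\varsigma_j\sum_k\mathsf C_{jk}(\psi_j+\psi_k)$. This matrix is symmetric for the inner product with weights $\gamma_j^2$. By the choice of the $\chi_k$,
\[
\sum_j\gamma_j^2\bar\psi_j(\Lambda\psi)_j=\nu^{-2}\sum_{k=2,3}\gamma_1^2\gamma_k^2|\mathsf c_k|\,|\psi_1+\psi_k|^2 .
\]
Thus $\Lambda$ is nonnegative, and its kernel is spanned by $(1,-1,-1)$.

Suppose that $\mu\ne0$. By Lemma~\ref{pvlemma}(b), $(\mu-A)^{-1}$ is uniformly bounded. Then \eqref{k1} and \eqref{k2} give
\[
|\dot Z|\le Ch|\psi|,\qquad\varrho_j=-\frac{h\mu}{2\beta_j}\psi_j+O(h^2)|\psi| .
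\]
Inserting these in \eqref{k3} yields
\begin{equation}\label{last}
(\mu^2-\Lambda)\psi=O(\ell+h|\mu|)\,|\psi| .
\end{equation}
Since $\mu^2\le-1$, the left side has norm at least $c|\mu|^2|\psi|$. For large $N$ this forces $\psi=0$, and so $\ker\mathsf M(\mu)=\{0\}$.

If $\mu=0$, impose the two linear conditions $\Im\dot Z_1=0$ and $\psi_1=0$. The matrices $A$ and $\Lambda$ are injective on the resulting subspaces. The same argument leads to \eqref{last} and shows that the element vanishes. Hence $\dim\ker\mathsf M(0)\le2$.
\end{proof}

\section{Collapsing vortex sheets}\label{collapse}

Fix $\eta$, $N$, and $z^*$ as in Theorem~\ref{core}. Constants may now depend on all of them.

\subsection{Abstract operator equation}

We first identify the cokernel of $\mathscr L$. Put
\[
v^1:=iz^*,\qquad v^2:=\nu\partial_\tau z^*,\qquad f_j^n:=\gamma_j^*\overline{v_j^n}\quad(n=1,2).
\]
The motion $z^*$ is not a rigid rotation, so $v^1$ and $v^2$ are linearly independent over $\R$. Therefore the Gram matrix
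\begin{equation}\label{gram}
\Big(\sum_j\gamma_j^*\Re\av{v_j^nf_j^{n'}}\Big)_{n,n'=1,2}
\end{equation}
is invertible. Differentiating Lemma~\ref{balance} at $z^*$, with $b=0$, shows that both functionals $f\mapsto\sum_j\gamma_j^*\Re\av{v_j^nf_j}$ annihilate the range of $\mathscr L$. Let $\X'$ be a closed complement of $\ker\mathscr L$. By Theorem~\ref{core}(c),
\begin{equation}\label{iso}
(\dot z,\dot\lambda)\mapsto\mathscr L\dot z+\dot\lambda_1f^1+\dot\lambda_2f^2\quad\text{is an isomorphism }\X'\times\R^2\to\Y^3 .
\end{equation}

We now add a fourth pair. Take parameters $\xi\in\R$, $\zeta\in\C$, and $\phi\in\R/2\pi\Z$, and set
\begin{gather*}
\gamma:=(1+\eta^2-g\xi^2,\,-1,\,-\eta^2,\,g\xi^2),\qquad e:=e^{i((N-1)\tau+\phi)},\\
z_4:=X/\zeta,\qquad X:=1+c(\tau)+\xi\bar\zeta\,e\,a(s,\tau).
\end{gather*}
The unknowns $g\in\R$ and $c,a\in\X$ are normalized by
\[
\av c=0,\qquad\int a\,d\sigma=0,\qquad\Im\av{sa}=0 .
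\]
Note that $\sum_j\gamma_j=0$. We call the parameters \emph{physical} if $|\zeta|=\xi>0$. In that case the new arcs have length of order $\xi$ and lie at distance about $1/\xi$ from the origin.

Define
\[
E_1(w):=g\int\frac{d\sigma(s')}{w+X(s')}-\frac{2g}w,\qquad E_2(w):=\sum_{k\le3}\gamma_k\int\frac{2z_k(s')^2\,d\sigma(s')}{w\,(w^2-\zeta^2z_k(s')^2)},
\]
and
\[
\tilde E_n:=\frac{E_n(X)-\int E_n(X)\,d\sigma}{\xi\bar\zeta e}.
\]
The $\tilde E_n$ extend analytically across $\xi\bar\zeta=0$, as one sees by expanding $E_n$ about $1+c$. For physical parameters,
\[
\bar\zeta\,\gamma_4\B[z_4]=g\,\xi\zeta\bar e\,\B[a],\qquad\bar\zeta\,\E_4(z_4)=\xi^4E_1(X)+\xi^2\zeta^2E_2(X).
\]

Let $\Res^{\rm in}$ denote the operator \eqref{profile} for the first three pairs alone. With further unknowns $b\in\C$, $\lambda\in\R^2$, $\varepsilon\in\R$, and $(z_1,z_2,z_3)\in z^*+\X'$, consider the system
\begin{subequations}\label{ext}
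\begin{gather}
\Res_j^{\rm in}(z,b,\gamma)+g\xi^2\zeta^2\int\frac{2z_j\,d\sigma(s')}{X(s')^2-\zeta^2z_j^2}+\lambda_1f_j^1+\lambda_2f_j^2=0\qquad(j\le3),\label{e1}\\
(i\nu\partial_\tau+b)(1+\bar c)=\int\big(\xi^4E_1(X)+\xi^2\zeta^2E_2(X)\big)\,d\sigma,\label{e2}\\
\big(i\nu\partial_\tau+\nu(N-1)+\Re b+i\varepsilon\big)\bar a-g\B[a]=e^2\big(\xi^2\bar\zeta^2\tilde E_1+\xi^4\tilde E_2\big),\label{e3}\\
\sum_{j\le3}\gamma_j\av{|z_j|^2}+g\av{|X|^2}=0 .\label{e4}
\end{gather}
\end{subequations}

For physical parameters these equations have the following meaning.
\begin{itemize}
\item \eqref{e1} says that $\Res_j=-\lambda_1f_j^1-\lambda_2f_j^2$ for $j\le3$.
\item \eqref{e2} is the $\sigma$-mean of the equation $\bar\zeta\Res_4=0$.
\item If $\varepsilon=\Im b$, then \eqref{e3} is the rest of that equation, divided by $\xi\zeta\bar e$. Here we used $\xi^4\bar\zeta/\zeta=\xi^2\bar\zeta^2$ and $\xi^2\zeta^2\cdot\bar\zeta/\zeta=\xi^4$.
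\item \eqref{e4} says that $J=0$.
\end{itemize}
The advantage of the form \eqref{ext} is that it is analytic in $\xi$ and $\zeta$ as \emph{independent} variables near zero.

\begin{lemma}[Continuation]\label{cont}
For small $|\xi|$ and $|\zeta|$ and all $\phi$, the system \eqref{ext} has a solution that is analytic in $(\xi,\zeta,\phi)$. It differs by $O(\xi^2)$ from
\begin{equation}\label{base}
z=z^*,\quad \lambda=0,\quad b=0,\quad c=0,\quad\varepsilon=0,\quad g=g_0,\quad a=\alpha_0s,
\end{equation}
where $g_0:=-J^*>0$ and $\alpha_0:=\sqrt{2g_0/(\nu(N-1))}$.
\end{lemma}

\begin{proof}
At $\xi=0$ the system does not depend on $(\zeta,\phi)$, and \eqref{base} solves it. For $\xi\ne0$, the residual of \eqref{base} is $O(\xi^2)$. It suffices to show that the linearization at $\xi=0$ is invertible.

This linearization is triangular. Equation \eqref{e2} determines $(\dot b,\dot c)$. Next, \eqref{e1} determines $(\dot z,\dot\lambda)$, by \eqref{iso}, and then \eqref{e4} determines $\dot g$. Finally, \eqref{e3} acts on the remaining unknowns by
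\[
(\dot a,\dot\varepsilon)\mapsto\nu\mathscr D_{N-1}\dot a+i\dot\varepsilon\alpha_0s,
\]
with $\tau$ in place of $\theta$. By \eqref{elliptic}, this map is invertible on all modes other than $(1,0)$. On that mode $\dot a=\varrho s$ with $\varrho$ real, and the image is $(2\nu(N-1)\varrho+i\alpha_0\dot\varepsilon)s$. The analytic implicit function theorem now applies, uniformly in $\phi$.
\end{proof}

\subsection{The reduced equation}

It remains to solve the scalar equation $\varepsilon=\Im b$. Its two sides are the rates of change of the length of the distant arcs and of their distance from the origin.

\begin{lemma}[Rates]\label{rates}
We have $\varepsilon=\xi^4\mathcal S$ and $\Im b=\xi^2\mathcal T$, where $\mathcal S$ and $\mathcal T$ are analytic functions of $(\xi,\zeta,\phi)$ and
\begin{equation}\label{ST}
\mathcal S(0,0,\phi)=-6\Im\big(e^{2i\phi}\hat Q\big),\qquad\mathcal T(0,\zeta,\phi)=2\Im\sum_{n\ge1}\av{Q_{2n}}\zeta^{2n}.
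\end{equation}
For physical parameters, $\mathcal T=O(\xi^3)$.
\end{lemma}

\begin{proof}
Averaging \eqref{e2} gives $\Im b=\xi^2\mathcal T$ with
\[
\mathcal T=\Im\big(\zeta^2\av{E_2(X)}+\xi^2\av{E_1(X)}\big).
\]
At $\xi=0$ we have $X=1$ and $z=z^*$. Expanding $E_2(1)$ in a geometric series gives the second formula in \eqref{ST}. Since $\av{Q_2}=0$ and $\av{E_1(X)}=-\frac32g+O(\xi)$ with $g$ real,
\[
|\mathcal T|\le C\big(|\zeta|^4+|\xi||\zeta|^2+|\xi|^3\big).
\]

Now multiply \eqref{e3} by $a$, average, and take the imaginary part. Using $\int a\B[a]\,d\sigma=\frac12$, we get
\[
\varepsilon\av{|a|^2}=\Im\big(\xi^2\bar\zeta^2\av{e^2a\tilde E_1}+\xi^4\av{e^2a\tilde E_2}\big).
\]
If the unknowns are replaced by their values \eqref{base}, then $a\tilde E_1$ becomes a power series in $\xi\bar\zeta e$ whose coefficients depend only on $s$. The average of $e^2a\tilde E_1$ is then zero. By Lemma~\ref{cont}, the true average is therefore $O(\xi^2)$, and $\mathcal S:=\varepsilon/\xi^4$ is analytic. At $\xi=\zeta=0$ the term containing $\tilde E_1$ drops out. There $E_2(w)=2Q_2w^{-3}$, so $\tilde E_2=-6Q_2\alpha_0s$. This gives the first formula in \eqref{ST}.
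\end{proof}

\subsection{Proof of Theorem~\ref{main} and Corollary~\ref{cor}}

\begin{proof}[Proof of Theorem~\ref{main}]
Since $\hat Q\ne0$, the function $\mathcal S(0,0,\cdot)$ has a simple zero $\phi_0$. Fix a small closed interval $I_0$ about $\phi_0$. For small $(\xi,\zeta)$, the function $\mathcal S(\xi,\zeta,\cdot)$ has exactly one zero $\Phi(\xi,\zeta)$ in $I_0$, and $\Phi$ is analytic. At the endpoints of $I_0$, the values of $\mathcal S$ have opposite signs and are bounded away from zero.

Expand
\[
\mathcal T_0(\xi,\zeta):=\mathcal T(\xi,\zeta,\Phi(\xi,\zeta))=\sum_{p,q\ge0}t_{pq}(\xi)\zeta^p\bar\zeta^q .
\]
By \eqref{ST} and Theorem~\ref{core}(b), $t_{2N,0}(0)=-i\av{Q_{2N}}\ne0$. The $2N$-th Fourier coefficient of $\mathcal T_0(\xi,\cdot)$ on the physical circle $|\zeta|=\xi$ is
\[
\sum_{q\ge0}t_{2N+q,q}(\xi)\,\xi^{2N+2q}=\xi^{2N}\big(-i\av{Q_{2N}}+O(\xi)\big).
\]
Hence, for every small $\xi>0$, we can choose $\zeta$ with
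\begin{equation}\label{nonzero}
|\zeta|=\xi,\qquad\mathcal T_0(\xi,\zeta)\ne0 .
\end{equation}

For this choice, Lemma~\ref{rates} gives $\varepsilon-\Im b=\xi^4(\mathcal S+O(\xi))$, which changes sign on $I_0$. Choose $\phi\in I_0$ at which it vanishes. If the common value $\varepsilon=\Im b$ were zero, we would have $\mathcal S=\mathcal T=0$. The first equality would give $\phi=\Phi(\xi,\zeta)$, and the second would then contradict \eqref{nonzero}. Thus $\Im b\ne0$.

We now have $\Res_4=0$ and $\Res_j=-\lambda_1f_j^1-\lambda_2f_j^2$ for $j\le3$. Because $J=0$ and $\sum_j\gamma_j=0$, the right sides in Lemma~\ref{balance} vanish. The two balance laws are therefore a homogeneous linear system for $\lambda$. Its matrix differs from \eqref{gram} by $O(\xi^2)$, so $\lambda=0$.

We have found a $2\pi$-periodic analytic solution of \eqref{profile} with $m=4$ and $\Im b\ne0$. As explained after \eqref{profile}, this yields \eqref{dss} for any $\kappa>0$. The profile arcs are embedded, have diameter $O(N^{-1/2})$ once $\xi$ is small, and lie at distances bounded below independently of $N$. Taking $N$ large proves the last assertion.
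\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For $t<\kappa$ we have $F(x,t)=L^{-1}F_0(x/L,\tau)$, where $|L|^2=1-t/\kappa$ and $F_0$ is periodic in $\tau$. The function $F_0$ is odd in $x$ and has zero circulation at infinity. With Lemma~\ref{velocity}(a), this gives $|F_0|\le C(1+|x|)^{-3}$ and a uniform bound on the total variation of $\nabla F_0$. The total variation of the gradient is invariant under the rescaling, while
\[
\|u(t)\|_{L^q}\le C(\kappa-t)^{1/q-1/2},\qquad\int_{|x|>R}|u(t)|^2\le C(\kappa-t)^2R^{-4}.
\]
By Lemma~\ref{velocity}(b), the energy is a positive constant. This proves (b) and the regularity in (a).

Let $\Psi$ be a divergence-free test field and $t_1<\kappa$. Then
\[
\int_{-\infty}^{t_1}\!\int\big(u\cdot\partial_t\Psi+u\otimes u:\nabla\Psi\big)\,dx\,dt=\int u(t_1)\cdot\Psi(t_1)\,dx .
\]
The right side tends to zero as $t_1\nearrow\kappa$, so the extension by zero is a weak solution. Part (c) follows from time reversibility.
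\end{proof}

\appendix
\section{Obstructions to collapse}\label{app}

\begin{proof}[Proof of Theorem~\ref{rigid}]
(a) Let $m_R$ be the uniform probability measure on the boundary of the disk. Its logarithmic potential equals $\log(1/R)$ on the closed disk. The signed measure $\omega/2\pi-\Gamma m_R$ has total mass zero, so its logarithmic energy is nonnegative \cite[Lemma I.1.8]{ST}. This energy equals $\mathcal H-\Gamma^2\log(1/R)$.

(b) Apply Stokes' theorem on $\C\setminus\Sigma(t)$. The endpoints contribute nothing, by Lemma~\ref{velocity}(a), and neither does infinity. Write $F_\pm=Y_j\pm D_j$ with $Y_j=\partial_t\bar x_j$. Integrating by parts along each arc, and using that $D_j$ vanishes at $s=\pm1$, we get
\[
\int_{\C\setminus\Sigma(t)}|\partial_xF|^2=\frac1{2i}\sum_j\int\big(\bar F_+\,dF_+-\bar F_-\,dF_-\big)=2\sum_j\Im\int\bar D_j\,dY_j .
\]
By Lemma~\ref{velocity}(a),
\[
\bar D_j\,dY_j=-\pi\gamma_j\,\frac{\partial_t\partial_s\bar x_j}{\partial_s\bar x_j}\,d\sigma ,
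\]
which gives the equality in \eqref{mono}. The integral is positive, because otherwise $F$ would vanish identically. Finally, if $x_j=x_0(t)+L(t)X_j(s)$, the left side of \eqref{mono} equals $\Gamma\Im(\partial_tL/L)$, and this is zero when $\Gamma=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCK} E. Bru\`e, M. Colombo, and A. Kumar, \emph{Flexibility of two-dimensional Euler flows with integrable vorticity}, arXiv:2408.07934.

\bibitem{CO} R. E. Caflisch and O. F. Orellana, \emph{Singular solutions and ill-posedness for the evolution of vortex sheets}, SIAM J. Math. Anal. 20 (1989).

\bibitem{CQZ} D. Cao, G. Qin, and C. Zou, \emph{Co-rotating and traveling vortex sheets for the 2D incompressible Euler equation}, arXiv:2108.06909.

\bibitem{CW} D. Chae and J. Wolf, \emph{Energy concentrations and Type I blow-up for the 3D Euler equations}, Comm. Math. Phys. 376 (2020).

\bibitem{CWW} R. M. Chen, S. Walsh, and M. H. Wheeler, \emph{Finite-time self-similar implosion of hollow vortices}, arXiv:2506.04093.

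\bibitem{Del} J.-M. Delort, \emph{Existence de nappes de tourbillon en dimension deux}, J. Amer. Math. Soc. 4 (1991).

\bibitem{DW} J. Demmel and E. Wiedemann, \emph{Existence of vortex sheets without distinguished sign}, arXiv:2612.48557.

\bibitem{DM} R. J. DiPerna and A. J. Majda, \emph{Concentrations in regularizations for 2-D incompressible flow}, Comm. Pure Appl. Math. 40 (1987).

\bibitem{DR} J. Duchon and R. Robert, \emph{Global vortex sheet solutions of Euler equations in the plane}, J. Differential Equations 73 (1988).

\bibitem{Gro} W. Gr\"obli, \emph{Specielle Probleme \"uber die Bewegung geradliniger paralleler Wirbelf\"aden}, Z\"urich, 1877.

\bibitem{HRS} M. Hampton, G. E. Roberts, and M. Santoprete, \emph{Relative equilibria in the four-vortex problem with two pairs of equal vorticities}, J. Nonlinear Sci. 24 (2014).

\bibitem{JS} I.-J. Jeong and A. R. Said, \emph{Logarithmic spirals in 2d perfect fluids}, preprint, 2023.

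\bibitem{Li} S. Li, \emph{Global weak solutions to the two-dimensional Euler equations with initial vorticity of arbitrary sign}, arXiv:2611.39779.

\bibitem{LNS} M. C. Lopes Filho, H. J. Nussenzveig Lopes, and S. Schochet, \emph{A criterion for the equivalence of the Birkhoff--Rott and Euler descriptions of vortex sheet evolution}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem{LY} T. Luo and S. Yang, \emph{Cavity collapse and kinetic energy concentration in three-dimensional free-boundary Euler flow}, arXiv:2610.23605.

\bibitem{Moo} D. W. Moore, \emph{The spontaneous appearance of a singularity in the shape of an evolving vortex sheet}, Proc. Roy. Soc. London Ser. A 365 (1979).

\bibitem{ON} K. A. O'Neil, \emph{Collapse and concentration of vortex sheets in two-dimensional flow}, Theor. Comput. Fluid Dyn. 24 (2010).

\bibitem{PLS} B. Protas, S. G. Llewellyn Smith, and T. Sakajo, \emph{Finite rotating and translating vortex sheets}, arXiv:2101.09570.

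\bibitem{ST} E. B. Saff and V. Totik, \emph{Logarithmic Potentials with External Fields}, Springer, 1997.

\bibitem{Sche} V. Scheffer, \emph{An inviscid flow with compact support in space-time}, J. Geom. Anal. 3 (1993).

\bibitem{Scho} S. Schochet, \emph{The weak vorticity formulation of the 2-D Euler equations and concentration-cancellation}, Comm. Partial Differential Equations 20 (1995).

\bibitem{Wu} S. Wu, \emph{Mathematical analysis of vortex sheets}, Comm. Pure Appl. Math. 59 (2006).

\bibitem{Yud} V. I. Yudovich, \emph{Non-stationary flow of an ideal incompressible liquid}, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).

\end{thebibliography}

\end{document}
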